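\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{conjecture}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\pr}{pr}

\title{Profinite rigidity of \(\SL_2(\Z[1/p])\) and bounded flats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{20E18, 20F65, 22E40, 37A17}
\keywords{arithmetic groups, profinite rigidity, Grothendieck pairs, diagonal actions}

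\begin{document}

\begin{abstract}
We show that a finitely presented residually finite group with the same finite quotients as \(\SL_2(\Z[1/p])\) is isomorphic to it, unless the \(p\)-adic analogue of the Cassels--Swinnerton-Dyer conjecture on bounded diagonal orbits is false. Under that conjecture, Grothendieck's question on finitely presented subgroups has a positive answer for this higher rank lattice and its finite index subgroups. Without any conjecture, we prove that \(\SL_2(\Z[1/p])\) is determined by its finite quotients among the finitely presented residually finite groups that are not SQ-universal, and that no residually finite hyperbolic group has the same finite quotients.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime \(p\) and let \(\Gamma = \SL_2(\Z[1/p])\), an irreducible lattice in \(G = \SL_2(\R) \times \SL_2(\Q_p)\). By a theorem of Serre~\cite{Serre}, the finite index subgroups of \(\Gamma\) have finite abelianization, and \(\Gamma\) has the congruence subgroup property (CSP) in the form
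\[ \widehat{\Gamma} = \prod_{q \neq p} \SL_2(\Z_q). \]
We ask whether this profinite group remembers \(\Gamma\). The symbol ``\(\approx\)'' stands for abstract commensurability.

\begin{definition}
A group \(\Lambda\) is \emph{rigid among finitely presented groups} if \(\widehat{\Delta} \cong \widehat{\Lambda}\) implies \(\Delta \cong \Lambda\) for every finitely presented residually finite group \(\Delta\). It is \emph{solitary among finitely presented groups} if for every such \(\Delta\), the relation \(\widehat{\Delta} \approx \widehat{\Lambda}\) implies \(\Delta \approx \Lambda\).
\end{definition}

We prove that \(\Gamma\) has both properties if a conjecture from homogeneous dynamics holds, and we find unconditional restrictions on any counterexample. This falls short of absolute profinite rigidity in two ways: the conjecture is open, and \(\Delta\) has to be finitely presented rather than finitely generated. We have not been able to remove either restriction.

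\subsection{Motivation}
Grothendieck~\cite{Gro} asked whether a homomorphism of finitely presented residually finite groups is an isomorphism if it induces one on profinite completions. The answer is negative in general~\cite{BG}. Platonov and Tavgen'~\cite{PT} raised the corresponding problem for finitely generated subgroups of arithmetic groups with CSP.

This problem is what separates the known results on higher rank arithmetic groups from profinite rigidity. Baumann and Kammeyer~\cite{BK} classify the congruence rigid algebraic groups outside type \(D_4\). Building on Spitler~\cite{Spitler}, they deduce profinite solitude for higher rank arithmetic subgroups with CSP, provided that these are strongly Grothendieck rigid. They point out that no instance of this last hypothesis has been verified. The difficulty is that a competitor would be a Zariski dense subgroup of infinite index, and there is no structure theory for such subgroups.

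\subsection{Approach and methods}
Let \(\Hy\) be the hyperbolic plane and let \(T\) be the Bruhat--Tits tree of \(\SL_2(\Q_p)\). The group \(\Gamma\) acts properly on \(X = \Hy \times T\). A \emph{flat} is a product \(\ell \times \lambda\) of geodesic lines \(\ell \subset \Hy\) and \(\lambda \subset T\). It is \emph{bounded} if its image in \(\Gamma \backslash X\) is relatively compact, and \emph{periodic} if its stabilizer in \(\Gamma\) acts cocompactly on it.

\begin{conjecture} \label{conj}
Every bounded flat in \(X\) is periodic.
\end{conjecture}

Equivalently, every relatively compact orbit of the diagonal subgroup of \(G\) on \(\Gamma \backslash G\) is compact. This is the \(S\)-arithmetic analogue of the conjecture of Cassels--Swinnerton-Dyer~\cite{CSD} and Margulis~\cite{Margulis} for \(\SL_3(\Z) \backslash \SL_3(\R)\). The action is the one through which Einsiedler and Kleinbock~\cite{EK} study the \(p\)-adic Littlewood conjecture. By Lindenstrauss's measure classification~\cite{Lin}, its compact invariant sets carry no measure of positive entropy.

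We make no attempt to rule out subgroups of infinite index. We show instead that they have too many finite quotients. A finitely presented subgroup \(H \le \Gamma\) splits as a finite graph of finitely generated free groups, and we look at the stabilizers of long paths in the Bass--Serre tree. If these are eventually cyclic, a separability theorem of Huang and Wise applies, and \(H\) is \emph{large}: a finite index subgroup maps onto a free group of rank two. Otherwise their limit sets sweep out strips of increasing width in \(X\). If \(H\) has infinite index, the strips stay away from the cusp, and a non-periodic bounded flat appears in the limit.

\subsection{Results}
Recall that a group is \emph{SQ-universal} if every countable group embeds into one of its quotients. The following alternative is the core of the article.

\begin{theorem} \label{thm:alt}
Let \(H \le \Gamma\) be finitely presented, of infinite index, and not virtually solvable. Then \(H\) is SQ-universal. If \(H\) is not large, then \(H\) is not hyperbolic, and \(X\) contains a non-periodic flat whose image in \(H \backslash X\) is relatively compact.
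\end{theorem}

\begin{theorem} \label{thm:main}
Let \(\Delta\) be a finitely presented residually finite group. Suppose either that \(\widehat{\Delta} \cong \widehat{\Gamma}\) and \(\Delta \not\cong \Gamma\), or that \(\widehat{\Delta} \approx \widehat{\Gamma}\) and \(\Delta \not\approx \Gamma\). Then
\begin{enumerate}[label=(\roman*)]
\item \(\Delta\) is SQ-universal,
\item \(\Delta\) is not hyperbolic, and
\item \(X\) contains a bounded flat that is not periodic.
\end{enumerate}
\end{theorem}

Both theorems are unconditional. Parts (i) and (ii) have the following consequence.

\begin{corollary} \label{cor:uncond}
The group \(\Gamma\) is determined by its finite quotients among finitely presented residually finite groups that are not SQ-universal. No residually finite hyperbolic group is profinitely commensurable with \(\Gamma\).
\end{corollary}

The first class contains every finitely presented residually finite group with countably many normal subgroups, and hence \(\Gamma\) itself.

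\begin{corollary} \label{cor:cond}
Assume Conjecture~\ref{conj} for the prime \(p\).
\begin{enumerate}[label=(\roman*)]
\item The group \(\Gamma\) is rigid and solitary among finitely presented groups.
\item If \(\Lambda \le \Gamma\) has finite index, then no proper finitely presented subgroup \(H < \Lambda\) induces an isomorphism \(\widehat{H} \cong \widehat{\Lambda}\).
\item Every finitely presented subgroup of \(\Gamma\) is of finite index, virtually solvable, or large.
\end{enumerate}
\end{corollary}

\subsection{Relation to previous work}
Absolute profinite rigidity was first obtained for certain lattices in \(\PSL_2(\C)\) by Bridson, McReynolds, Reid and Spitler~\cite{BMRS}. The embedding argument of Section~\ref{sec:emb} adapts their method and that of~\cite{Spitler} to \(\Gamma\). Bridson, Reid and Spitler~\cite{BRS} showed that rigidity among finitely presented groups is strictly weaker than absolute rigidity. We know of no unconditional proof of either property for an irreducible higher rank lattice.

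Brody, Fisher, Mj and van Limbeek~\cite{BFMvL} study the Greenberg--Shalom hypothesis. It implies that every subgroup of \(\Gamma\) that is irreducible in \(G\) has finite index, so it would give the conclusions of Corollary~\ref{cor:cond} even for finitely generated groups. They note that its many consequences may cast doubt on it. Our argument is compatible with the existence of irreducible subgroups of infinite index. Its source of finite quotients is Wise's theory of quasiconvex hierarchies~\cite{Wise}, in the form given by Huang and Wise~\cite{HW}.

\subsection{Outline}
Section~\ref{sec:emb} deduces Theorem~\ref{thm:main} and the corollaries from Theorem~\ref{thm:alt}. In Section~\ref{sec:split}, we split a finitely presented subgroup and control its cusps. Section~\ref{sec:flats} treats the case in which long paths have non-cyclic stabilizers, and Section~\ref{sec:stature} treats the opposite case. Section~\ref{sec:proof} completes the proof of Theorem~\ref{thm:alt}.

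\section{Profinite solitude and subgroups} \label{sec:emb}

In this section, we realize a competitor of \(\Gamma\) as a subgroup of \(\Gamma\). We write \(\pr_q\) for the projection of \(\widehat{\Gamma}\) to \(\SL_2(\Z_q)\).

\begin{lemma} \label{lem:cont}
Let \(U \le \widehat{\Gamma}\) be open and let \(r \neq p\) be a prime such that \(U\) contains the factor \(\SL_2(\Z_r)\). Then every continuous homomorphism \(\theta \colon U \to \SL_2(\Z_r)\) with Zariski dense image is \(\GL_2(\Q_r)\)-conjugate to \(\varepsilon \cdot \pr_r\) for some character \(\varepsilon \colon U \to \{\pm 1\}\).
\end{lemma}

\begin{proof}
Write \(U = \SL_2(\Z_r) \times U'\). For \(q \neq r\), the normal subgroup \(U \cap \SL_2(\Z_q)\) is virtually pro-\(q\). So its image is finite, and hence central by Zariski density. These subgroups topologically generate an open subgroup of \(U'\). Thus \(\theta(U')\) is finite and \(\theta(\SL_2(\Z_r))\) is infinite.

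The differential of \(\theta\) on \(\SL_2(\Z_r)\) is therefore an automorphism of \(\mathfrak{sl}_2(\Q_r)\), which is conjugation by an element of \(\GL_2(\Q_r)\). After conjugating, \(\theta\) agrees with \(\pr_r\) on an open normal subgroup of \(\SL_2(\Z_r)\). For every \(u \in U\), the matrix \(\pr_r(u)^{-1}\theta(u)\) centralizes this subgroup, so it equals \(\pm 1\).
\end{proof}

\begin{proposition} \label{prop:emb}
Let \(\Delta\) be finitely generated and residually finite, and suppose that \(\widehat{\Delta}\) is isomorphic to an open subgroup \(U \le \widehat{\Gamma}\). Then a finite index subgroup of \(\Delta\) embeds into \(\Gamma\) with Zariski dense image. If \(U = \widehat{\Gamma}\), then \(\Delta\) itself embeds into \(\Gamma\), with dense image in \(\widehat{\Gamma}\).
\end{proposition}

\begin{proof}
Identify \(\Delta\) with a dense subgroup of \(U\). Let \(\rho_q\) be the restriction of \(\pr_q\) to \(\Delta\) and let \(\chi_q\) be its trace. Each \(\rho_q\) has Zariski dense image.

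Choose primes \(q, q' \neq p\) and field embeddings \(\iota \colon \Q_q \to \C\) and \(\iota' \colon \Q_{q'} \to \C\). The matrix entries of \(\iota\rho_q\) and \(\iota'\rho_{q'}\) lie in a finitely generated ring. By Cassels's theorem~\cite{Cassels}, this ring embeds into \(\Z_r\) for infinitely many primes \(r\). The two resulting representations extend to \(U\), and Lemma~\ref{lem:cont} gives
\[ \iota \chi_q = \varepsilon \cdot \iota' \chi_{q'} \qquad \text{for some } \varepsilon \colon \Delta \to \{\pm 1\}. \]
It follows that for \(\delta \in \Delta\), the number \(\iota\chi_q(\delta)^2\) depends neither on \(\iota\) nor on \(q\). So it is rational, and it is a square in \(\Z_q\) for all \(q \neq p\). Hence it is a square in \(\Z[1/p]\). Fix a prime \(q_0 \neq p\), with \(q_0 = 2\) if \(p\) is odd, and put \(\chi = \chi_{q_0}\). Then \(\chi\) takes values in \(\Z[1/p]\), and \(\chi_q = \varepsilon_q \chi\) for characters \(\varepsilon_q \colon \Delta \to \{\pm 1\}\) with \(\varepsilon_{q_0} = 1\).

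Next we remove the signs. In general, let \(\Delta_0\) be the intersection of the kernels of the finitely many characters \(\Delta \to \{\pm 1\}\). If \(U = \widehat{\Gamma}\), we put \(\Delta_0 = \Delta\) instead and argue as follows. The group \(\SL_2(\Z_q)\) has no quotient of order two for odd \(q\). So all \(\varepsilon_q\) are trivial if \(p = 2\), and they factor through \(\pr_2\) if \(p\) is odd. Thus \(g \mapsto (\varepsilon_q(g) g_q)_q\) is an automorphism of \(\widehat{\Gamma}\), by which we change the identification. In all cases we now have \(\chi_q = \chi\) on \(\Delta_0\) for every \(q \neq p\).

The \(\Q\)-span of \(\rho_q(\Delta_0)\) is a quaternion algebra \(B\) over \(\Q\), and the \(\Z[1/p]\)-span is a \(\Z[1/p]\)-order in \(B\); see~\cite[Section~3.2]{MR}. The algebra \(B\) is the quotient of \(\Q\Delta_0\) by the radical of the form \((a,b) \mapsto \chi(ab)\), so it does not depend on \(q\). Therefore \(B\) splits at all primes \(q \neq p\). If \(B\) were a division algebra, it would ramify at both \(p\) and \(\infty\). The norm one group of the order would then be discrete in a compact group and hence finite, which is impossible. So \(B = M_2(\Q)\).

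Since \(\Z[1/p]\) is a principal ideal domain, the order is conjugate into \(M_2(\Z[1/p])\). We obtain \(\rho \colon \Delta_0 \to \Gamma\), and by the Skolem--Noether theorem \(\rho_q = g_q \rho g_q^{-1}\) on \(\Delta_0\) for some \(g_q \in \GL_2(\Q_q)\). The kernel of \(\rho\) lies in the kernel of every \(\rho_q\), so it is trivial.

Finally, let \(U = \widehat{\Gamma}\). Taking closures gives \(g_q^{-1} \SL_2(\Z_q) g_q \subseteq \SL_2(\Z_q)\), and equality holds by maximality of these compact subgroups. So conjugation by \((g_q)_q\) is an automorphism of \(\widehat{\Gamma}\) that carries \(\rho(\Delta)\) to the dense subgroup \(\Delta\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:alt}]
By Proposition~\ref{prop:emb}, a finite index subgroup of \(\Delta\) is isomorphic to a Zariski dense subgroup \(H \le \Gamma\). In the first case of the theorem, we can take \(H \cong \Delta\) dense in \(\widehat{\Gamma}\). A dense subgroup of finite index equals \(\Gamma\). So in both cases \(H\) has infinite index.

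The group \(H\) is finitely presented and not virtually solvable. It is not large, because \(\widehat{H} \approx \widehat{\Gamma}\) and all open subgroups of \(\widehat{\Gamma}\) have finite abelianization. Now Theorem~\ref{thm:alt} applies. Hyperbolicity is a commensurability invariant, and so is SQ-universality~\cite{Neumann}.
\end{proof}

Corollary~\ref{cor:uncond} follows, since \(\Gamma\) contains the Baumslag--Solitar group \(BS(1,p^2)\) and so is not commensurable with a hyperbolic group. Parts (i) and (iii) of Corollary~\ref{cor:cond} are immediate from Theorems~\ref{thm:main} and~\ref{thm:alt}. In part (ii), an isomorphism \(\widehat{H} \cong \widehat{\Lambda}\) prevents \(H\) from being virtually solvable or large. So \(H\) has finite index by (iii), and density gives \(H = \Lambda\).

\section{Splittings and cusps} \label{sec:split}

In this section, we replace \(T\) by a tree with finitely generated stabilizers and show that each cusp is seen by boundedly many of its vertices.

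Fix an odd prime different from \(p\) and let \(\Gamma' \le \Gamma\) be the principal congruence subgroup of that level. It is torsion-free and has no element of trace \(-2\), so it embeds into \(\PSL_2(\R)\). For a vertex \(x\) of \(T\), the stabilizer \(\Gamma_x\) is a conjugate of \(\SL_2(\Z)\). Thus \(\Gamma'_x\) is a free Fuchsian lattice whose parabolic fixed points are the points of \(\mathbb{P}^1(\Q)\). The words \emph{parabolic}, \emph{hyperbolic element}, \emph{axis} and \emph{limit set} always refer to the action on \(\Hy\).

\medskip
\noindent\textbf{Standing assumption.} In Sections~\ref{sec:split} to~\ref{sec:stature}, the subgroup \(H \le \Gamma'\) is finitely presented, has infinite index, is not virtually solvable, and fixes no vertex of \(T\).
\medskip

We use Dunwoody's resolution theorem~\cite{Dunwoody}, \cite[Chapter~VI]{DD}. It says that if a finitely presented group acts on a tree without inversions, then it acts without inversions on a second tree with finitely many orbits of edges and finitely generated vertex and edge stabilizers, whose vertex set maps equivariantly to that of the first. Let \(T_0\) be such a tree for the action of \(H\) on \(T\), and let
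\[ f \colon V(T_0) \longrightarrow V(T) \]
be the equivariant map. Choose \(D \ge 1\) such that adjacent vertices have images at distance at most \(D\). Each vertex stabilizer \(H_v \le \Gamma'_{f(v)}\) is a finitely generated free Fuchsian group.

Stabilizers of points and of pairs of points in \(\partial T = \mathbb{P}^1(\Q_p)\) are virtually solvable. So \(H\) fixes no vertex, no end, and no pair of ends of \(T\). Therefore it contains a free group of rank two acting freely on \(T\), and hence freely on \(T_0\). Passing to the minimal invariant subtree, we may assume that
\begin{equation} \label{eq:tree}
\text{\(T_0\) is minimal, is not a line, and has no end fixed by \(H\).}
\end{equation}
In particular \(T_0\) has no vertex of valence one. All paths in \(T_0\) will be oriented and geodesic. For a path or subtree \(S\), we write \(H_S\) for its pointwise stabilizer.

\begin{lemma} \label{lem:cyclic}
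If \(H\) contains a parabolic element fixing \(c \in \mathbb{P}^1(\Q)\), then the stabilizer \(H_c\) is infinite cyclic.
\end{lemma}

\begin{proof}
After conjugating in \(\Gamma\), we have \(c = \infty\). Let \(e_{12}(b)\) and \(e_{21}(b)\) denote the elementary matrices, and let \(I \neq 0\) be the group of all \(b \in \Z[1/p]\) with \(e_{12}(b) \in H\). If \(H_c\) has an element with eigenvalue \(\pm p^k\) for \(k \neq 0\), then \(I = p^{2k} I\) and \(I\) is not cyclic. Otherwise \(H_c \cong I\). So it is enough to show that \(I\) is cyclic.

Suppose not, and pick a positive integer \(m \in I\). Then \(I/m\Z\) is an infinite subgroup of \(\Z[1/p]/m\Z\), which is the direct sum of a finite group and a Pr\"ufer group. So \(I\) has finite index in \(\Z[1/p]\) and contains a nonzero ideal.

As \(H\) is not solvable, there is \(g \in H\) with \(g\infty \neq \infty\). Let \(u \in e_{12}(\Q)\) move \(g\infty\) to \(0\). Then \(uHu^{-1}\) contains \(e_{12}(J)\) and \(e_{21}(J)\) for a nonzero ideal \(J \subseteq \Z[1/p]\). By Vaserstein's theorem~\cite{Vas,Liehl}, these matrices generate a finite index subgroup of \(\Gamma\). Since \(u\) commensurates \(\Gamma\), the index of \(H\) is finite, a contradiction.
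\end{proof}

Let \(\Par(v)\) be the set of parabolic fixed points of \(H_v\). For \(c \in \mathbb{P}^1(\Q)\), put
\[ V_c = \{ v \in V(T_0) : c \in \Par(v) \}. \]

\begin{lemma} \label{lem:n0}
There is \(n_0\) with \(|V_c| \le n_0\) for all \(c\). Moreover, no vertex group \(H_v\) has the whole circle as its limit set.
\end{lemma}

\begin{proof}
A finitely generated Fuchsian group has finitely many orbits of parabolic fixed points. So the pairs \((v,c)\) with \(c \in \Par(v)\) form finitely many \(H\)-orbits. In particular each \(V_c\) is a finite union of \(H_c\)-orbits. The orbit of \(v \in V_c\) has \([H_c : H_c \cap H_v]\) elements, and this index is finite by Lemma~\ref{lem:cyclic}. Thus \(V_c\) is finite. Its size depends only on the \(H\)-orbit of \(c\), and it is nonempty for only finitely many orbits.

If the finitely generated group \(H_v\) had full limit set, it would have finite index in \(\Gamma'_{f(v)}\). Then the whole orbit \(Hv\) would lie in the finite set \(V_\infty\). So \(H\) would fix a vertex of \(T_0\), and hence one of \(T\).
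\end{proof}

\section{Strips and bounded flats} \label{sec:flats}

In this section, we construct a non-periodic bounded flat from long paths with non-cyclic stabilizers.

We first measure how far a point lies in the cusp. A vertex \(x\) of \(T\) is represented by a \(\Z\)-lattice \(L \subset \Q^2\) with \(L[1/p] = \Z[1/p]^2\). A point \(z \in \Hy\) is represented by a Euclidean norm on \(\R^2\). Given a line \(c \in \mathbb{P}^1(\Q)\), let \(w\) generate \(L \cap c\), and put
\[ h_c(z,x) = \frac{\operatorname{covol}_z(L)}{\|w\|_z^2}, \qquad h(z,x) = \max_c h_c(z,x). \]
These numbers do not depend on the representatives. The function \(h\) is continuous and \(\Gamma\)-invariant. For fixed \(x\), the sets \(\{h_c > t\}\) are horoballs at \(c\). Two independent lattice vectors span a sublattice of covolume at least \(\operatorname{covol}_z(L)\), and adjacent vertices are represented by lattices \(L' \subset L\) of index \(p\). This gives
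\begin{equation} \label{eq:height}
h_c(z,x)\, h_{c'}(z,x) \le 1 \ \text{ for } c \neq c', \qquad h_c(z,x') \ge p^{-d(x,x')} h_c(z,x).
\end{equation}

Let \(C_v \subset \Hy\) be the convex hull of the limit set of \(H_v\). It is empty if the limit set has fewer than two points. Finitely generated Fuchsian groups are geometrically finite, so for every \(t \ge 1\), the group \(H_v\) acts cocompactly on
\[ C_v(t) = \{ z \in C_v : h_c(z,f(v)) \le t \text{ for all } c \in \Par(v) \}. \]

\begin{definition}
A \emph{strip} of width \(n\) is a pair \((\omega, \ell)\), where \(\omega = (v_0, \dots, v_n)\) is a path in \(T_0\) and \(\ell\) is a geodesic line contained in every \(C_{v_i}\).
\end{definition}

\begin{lemma} \label{lem:thick}
There is \(t_1 \ge 1\) such that \(h(z,f(v_i)) \le t_1\) for every strip \((\omega,\ell)\) of width at least \(n_0\), all \(z \in \ell\), and all \(i\).
\end{lemma}

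\begin{proof}
By cocompactness, there is \(t_0 \ge 1\) that bounds \(h(\,\cdot\,,f(v))\) on \(C_v(1)\) for all \(v\). Suppose \(z \in C_v\) and \(h_c(z,f(v)) > t_0\). Then \(h_{c'}(z,f(v)) > 1\) for some \(c' \in \Par(v)\), and \eqref{eq:height} forces \(c = c'\). So \(v \in V_c\).

Put \(t_1 = p^{Dn_0} t_0\), and suppose \(h_c(z,f(v_i)) > t_1\) for some \(z \in \ell\). Choose a subpath of length \(n_0\) containing \(v_i\). By \eqref{eq:height} and the previous paragraph, all its \(n_0 + 1\) vertices lie in \(V_c\). This contradicts Lemma~\ref{lem:n0}.
\end{proof}

The group \(H\) acts cocompactly on
\[ Z = \{ (z,v) \in \Hy \times V(T_0) : z \in C_v(t_1) \}. \]
Choose a compact set \(Z_0\) with \(Z = HZ_0\), and define \(\pi \colon Z \to X\) by \(\pi(z,v) = (z,f(v))\). The fibers of \(\pi\) have at most \(m\) points for some constant \(m\). Indeed, \(Z_0\) involves finitely many vertices, and by properness each point of \(X\) lies in \(g\pi(Z_0)\) for boundedly many \(g \in H\). Finally, let
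\[ K = \{ (z,y) \in X : d(y,f(v)) \le D \text{ for some } (z,v) \in Z_0 \}. \]
This set is compact, so \(HK\) is closed in \(X\).

\begin{lemma} \label{lem:segment}
For every \(r \ge 1\) there is \(n \ge n_0\) with the following property. If a path \(\omega\) of length \(n\) belongs to a strip, then there is a segment \(\sigma \subset T\) of length \(2r\) between vertices such that \(\ell \times \sigma \subset HK\) for every strip \((\omega,\ell)\).
\end{lemma}

\begin{proof}
Take one strip \((\omega,\ell)\) and a point \(z \in \ell\). By Lemma~\ref{lem:thick}, the pairs \((z,v_i)\) are \(n+1\) distinct points of \(Z\). So \(f\) takes at least \((n+1)/m\) values on \(\omega\). As \(T\) is regular of finite valence, two of these values have distance at least \(2r\) if \(n\) is large. The geodesic between them is covered by the segments \([f(v_i),f(v_{i+1})]\). Let \(\sigma\) be a subsegment of length \(2r\). Each point of \(\sigma\) is within \(D\) of some \(f(v_i)\), and the claim follows from Lemma~\ref{lem:thick}.
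\end{proof}

We also need an elementary fact on geodesic flows.

\begin{lemma} \label{lem:flow}
Let \(\Sigma_1 \supseteq \Sigma_2 \supseteq \cdots\) be compact invariant sets of the geodesic flow \(\varphi_t\) of a complete hyperbolic surface, possibly disconnected. If each \(\Sigma_r\) contains infinitely many orbits, then \(\Sigma = \bigcap_r \Sigma_r\) contains an orbit that is not periodic.
\end{lemma}

\begin{proof}
Suppose all orbits in \(\Sigma\) are periodic. Choose points \(\xi_r \in \Sigma_r\) on pairwise distinct orbits. Along a subsequence they converge to a point of a periodic orbit \(o \subset \Sigma\), and none of them lies on \(o\).

Let \(W\) be a compact neighborhood of \(o\) that contains no other complete orbit. Such a neighborhood exists because two geodesics in \(\Hy\) at finite Hausdorff distance coincide. For large \(r\), the point \(\xi_r\) lies in the interior of \(W\), and there is a time \(s_r\) of least absolute value with \(\varphi_{s_r}(\xi_r) \in \partial W\). As the \(\xi_r\) approach \(o\), we have \(|s_r| \to \infty\). After passing to a subsequence, the \(s_r\) have constant sign and \(\varphi_{s_r}(\xi_r)\) converges to some \(\eta \in \Sigma \cap \partial W\). One half of the orbit of \(\eta\) lies in \(W\). Being periodic, the whole orbit lies in \(W\), so it equals \(o\). This contradicts \(\eta \in \partial W\).
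\end{proof}

\begin{proposition} \label{prop:flat}
Suppose that \(T_0\) contains arbitrarily long paths with non-cyclic stabilizer. Then \(HK\) contains a non-periodic flat, and \(H\) is not a hyperbolic group.
\end{proposition}

\begin{proof}
A non-cyclic stabilizer \(H_\omega\) is a non-elementary Fuchsian group, so its limit set is uncountable. Every geodesic with both endpoints in this limit set forms a strip with \(\omega\).

Let \(\mathcal{U}\) be the product of the unit tangent bundle of \(\Hy\) with \(V(T)\). For a unit vector \(u\), let \(\ell_u\) be the geodesic it determines. Let \(E_r \subset \mathcal{U}\) be the set of all \((u,x)\) such that \(\ell_u \times \sigma \subset HK\) for some segment \(\sigma\) of length \(2r\) with midpoint \(x\). The sets \(E_r\) are closed, decreasing, invariant under \(H\) and the geodesic flow, and compact modulo \(H\).

Let \(\Sigma_r\) be the image of \(E_r\) in \(\Gamma' \backslash \mathcal{U}\). This space is the unit tangent bundle of a finite union of hyperbolic surfaces. By Lemma~\ref{lem:segment} and the first paragraph, \(E_r\) contains uncountably many orbits. Since \(\Gamma'\) is countable, so does \(\Sigma_r\). By Lemma~\ref{lem:flow}, the set \(\bigcap_r \Sigma_r\) contains a non-periodic point. Compactness of \(H \backslash E_r\) lets us lift it to a point \((u,x) \in \bigcap_r E_r\).

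By K\"onig's lemma, there is a line \(\lambda \subset T\) through \(x\) with \(\ell_u \times \lambda \subset HK\). Suppose this flat is periodic. Its stabilizer in \(\Gamma'\) then acts cocompactly on it and permutes the lines \(\ell_u \times \{y\}\) over the vertices \(y\) of \(\lambda\). So the stabilizer of \(\ell_u \times \{x\}\) acts cocompactly on that line. This makes the image of \((u,x)\) in \(\Gamma' \backslash \mathcal{U}\) periodic, contrary to its choice.

For the second statement, take a strip \((\omega,\ell)\) of width \(n \ge n_0\) and parametrize \(\ell\) by arc length. For \(0 \le i \le n\) and \(t \in \Z\), choose \(g(i,t) \in H\) with \((\ell(t),v_i) \in g(i,t)Z_0\). If \((i,t)\) and \((i',t')\) are neighbors in the grid, then \(g(i,t)^{-1}g(i',t')\) moves \(\pi(Z_0)\) to within distance \(D+1\) of itself. So it lies in a fixed finite set, and \(g\) is Lipschitz for a word metric on \(H\). The orbit maps from \(H\) to \(\Hy\) and to \(T_0\) are Lipschitz, and they recover \(\ell(t)\) and \(v_i\) from \(g(i,t)\) up to bounded error.

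Therefore \(g\) is a quasi-isometric embedding of \(\{0,\dots,n\} \times \Z\), with constants independent of the strip. Its two boundary lines are uniform quasi-geodesics at finite Hausdorff distance, and this distance tends to infinity with \(n\). By the Morse lemma, \(H\) is not hyperbolic.
\end{proof}

\section{Finite stature} \label{sec:stature}

In this section, we show that \(H\) is large if long paths have cyclic stabilizers.

Let a group act on the Bass--Serre tree of a finite graph of groups. It has \emph{finite stature} with respect to the vertex groups if, for each vertex \(v\), the infinite pointwise stabilizers of subtrees containing \(v\) fall into finitely many conjugacy classes under the stabilizer of \(v\). These subgroups are exactly the infinite intersections of the stabilizer of \(v\) with families of conjugates of vertex groups.

\begin{theorem}[Huang--Wise {\cite[Theorem~1.3]{HW}}] \label{thm:HW}
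Consider the fundamental group of a finite graph of groups. Suppose that the vertex groups are hyperbolic and virtually compact special, that the edge groups are quasiconvex in their vertex groups, and that the group has finite stature with respect to the vertex groups. Then every quasiconvex subgroup of a vertex group is separable in the whole group.
\end{theorem}

The first two hypotheses hold for the action of \(H\) on \(T_0\), because all vertex and edge groups are finitely generated and free. For the third, we use two standard facts on finitely generated subgroups \(W_1, \dots, W_s\) of a free group \(F\) of finite rank; see~\cite{Stallings}.
\begin{enumerate}[label=(F\arabic*)]
\item The intersections \(W_1 \cap gW_2g^{-1}\) are finitely generated, and they are nontrivial for only finitely many double cosets \(W_1gW_2\).
\item The nontrivial intersections of arbitrary families of conjugates of the \(W_j\) fall into finitely many conjugacy classes.
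\end{enumerate}
To see (F2), conjugate such an intersection so that it contains a nontrivial cyclically reduced word. The intersection is the pointwise stabilizer of a set of vertices in the Schreier graphs of the \(W_j\). All these vertices are fixed by the word, so they lie in the finite cores of the graphs. This leaves finitely many possibilities.

\begin{proposition} \label{prop:stature}
Suppose that for some \(n\), every path of length \(n\) in \(T_0\) has cyclic, possibly trivial, stabilizer. Then \(H\) has finite stature.
\end{proposition}

\begin{proof}
We may assume \(n \ge n_0\). By Lemma~\ref{lem:n0}, no parabolic element fixes a path of length \(n\). So every nontrivial stabilizer of such a path is generated by a hyperbolic element.

We claim that for each \(k\), the paths of length \(k\) with nontrivial stabilizer form finitely many \(H\)-orbits and have finitely generated stabilizers. This holds for \(k \le 1\). Let \(\omega\) be such a path, ending at \(v\). The edges at \(v\) form finitely many \(H_v\)-orbits. Applying (F1) in \(H_v\) to \(H_\omega\) and the edge groups shows that the one-edge extensions of \(\omega\) with nontrivial stabilizer form finitely many \(H_\omega\)-orbits and have finitely generated stabilizers. The claim follows by induction.

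Now fix \(v\), and let \(S\) be a subtree containing \(v\) with \(H_S \neq 1\). Suppose first that \(S\) lies in the ball of radius \(2n\) about \(v\). Then \(H_S\) is an intersection of nontrivial stabilizers of paths of length at most \(2n\) starting at \(v\). By the claim and (F2), there are finitely many possibilities up to conjugacy in \(H_v\).

Otherwise \(S\) contains a path of length \(2n\). Then every vertex of \(S\) is the initial vertex of a path of length \(n\) in \(S\). So \(H_S\) is the intersection of the cyclic groups \(H_\omega\) over all paths \(\omega \subset S\) of length \(n\). Since \(H_S \neq 1\), these groups share an axis \(\ell\). By the claim, the traces of their generators lie in a finite set that does not depend on \(S\). At most two elements of \(\SL_2(\R)\) have a given axis and a given trace. Hence \(\ell\) determines \(H_S\) up to finitely many possibilities. Finally, \(\ell\) is the axis of \(H_\omega\) for a path \(\omega\) of length \(n\) starting at \(v\), so it lies in one of finitely many \(H_v\)-orbits.
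\end{proof}

\begin{corollary} \label{cor:large}
Under the hypothesis of Proposition~\ref{prop:stature}, the group \(H\) is large.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:HW}, the edge groups are separable in \(H\). There are finitely many orbits of incident pairs \((v,e)\). So there is a finite quotient \(\psi \colon H \to Q\) with
\[ [\psi(H_v) : \psi(H_e)] \ge \min(3, [H_v : H_e]) \]
for all of them. Let \(H_1 = \ker \psi\). In the finite connected graph \(H_1 \backslash T_0\), the valence of the image of \(v\) is the sum of the indices \([\psi(H_v) : \psi(H_e)]\) over the \(H_v\)-orbits of edges \(e\) at \(v\). By \eqref{eq:tree}, all valences are at least two and one is at least three. So the fundamental group of this graph is free of rank at least two, and it is a quotient of \(H_1\).
\end{proof}

\section{Proof of the alternative} \label{sec:proof}

In this final section, we combine the two cases and prove SQ-universality.

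\begin{proof}[Proof of Theorem~\ref{thm:alt}]
The hypotheses and conclusions are unchanged on passing between \(H\) and a subgroup of finite index. So we may assume \(H \le \Gamma'\). If \(H\) fixes a vertex of \(T\), then it is a non-abelian free group, which is large and SQ-universal. Otherwise the standing assumption of Section~\ref{sec:split} holds.

If \(H\) is not large, then by Corollary~\ref{cor:large} the tree \(T_0\) contains arbitrarily long paths with non-cyclic stabilizer. By Proposition~\ref{prop:flat}, the group \(H\) is not hyperbolic, and \(HK\) contains a non-periodic flat.

It remains to show that \(H\) is SQ-universal. If \(H\) is discrete in \(\PSL_2(\R)\), then it is a non-elementary finitely generated Fuchsian group. So it is large, and hence SQ-universal~\cite{Neumann}. Otherwise \(H\) is dense in \(\PSL_2(\R)\), because it is Zariski dense.

Fix a vertex \(v\) of \(T_0\). By Lemma~\ref{lem:n0}, the limit set of \(H_v\) misses an open arc. The elements of \(\PSL_2(\R)\) that move the limit set into this arc form a nonempty open set, which therefore contains some \(g \in H\). The groups \(H_v\) and \(H_{gv}\) are torsion-free and have disjoint limit sets, so \(H_v \cap H_{gv} = 1\).

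By a theorem of Minasyan and Osin~\cite[Theorem~2.1]{MO}, a group that acts minimally on a tree without a fixed end, and in which some pair of vertices has finite stabilizer, is virtually cyclic or acylindrically hyperbolic. In view of \eqref{eq:tree}, the group \(H\) is acylindrically hyperbolic. Such groups are SQ-universal~\cite[Theorem~8.1]{DGO}.
\end{proof}

The proof uses Conjecture~\ref{conj} only for flats that are bounded modulo a finitely presented subgroup of infinite index. This weaker statement would already give all of Corollary~\ref{cor:cond}. Finite presentability is used only to construct \(T_0\). So if \(\Gamma\) is coherent, which is an open question of Serre (see~\cite{BFMvL}), then Conjecture~\ref{conj} implies that \(\Gamma\) is absolutely profinitely rigid and that all its finite index subgroups are Grothendieck rigid.

\end{document}
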